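# The evidence in Bayesian regression when the dimension is comparable to the sample size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barber, Drton and Tan proved that the Laplace approximation to the marginal likelihood is accurate, uniformly over all models with at most $q$ of $p$ covariates, when $n$ exceeds roughly $q^3\log p$. For random designs, we prove that expectation propagation (EP) is uniformly accurate as soon as $q\log(ep/q)=o(n)$. We also prove that EP has a unique fixed point for every positive log-concave likelihood. Finally, for logistic and probit regression with Gaussian covariates and dimension proportional to $n$, we give an explicit formula for the marginal likelihood with relative error tending to zero.

## 1. Introduction

Consider a generalized linear model with $n$ observations, $d$ covariates and a Gaussian prior with precision $\Lambda\succ0$. Up to the normalizing constant of the prior, its marginal likelihood, or evidence, is
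$$Z=\int_{\mathbb R^d}e^{-U(\beta)}d\beta,\qquad U(\beta)=\tfrac12\beta^\top\Lambda\beta-b^\top\beta+\sum_{i=1}^nV_i(x_i^\top\beta).$$
Here $V_i$ is the negative log-likelihood of observation $i$, and the $x_i\neq0$ are the rows of the design $X$. Bayes factors require $Z$ with small *relative* error. For how large a model can a tractable deterministic formula provide this?

### Previous results

- **Uniformly over sparse models.** Barber, Drton and Tan [1] treat the Laplace approximation for $n\gtrsim q^3\max\{\log p,\log^3n\}$. The refined theory of Lee, Chae and Martin [2] still has a cubic condition, $s_0^3\log p=o(n)$, on the true sparsity $s_0$.
- **A single model.** The Laplace approximation holds for $d^2=o(n)$ and in general no further [3]. Katsevich and Katsevich [4] give expansions of any fixed order $L$ that hold for $d^{L+1}=o(n^L)$. They assume that the derivative tensors of the averaged log-likelihood are bounded through order $2L+2$. This is restrictive in regression, where one observation contributes a term of size $d^{j/2}/n$ to the $j$th tensor.
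- **The proportional regime $d\asymp n$.** For generalized linear models, $\log Z$ is known up to $o(n)$ in settings such as [5], and finite-dimensional posterior marginals are understood [6]. Liu and Yu [7] obtain error $O_P(1)$ for the linear model with a spherical prior. Ding and Sun [8] conjectured $O(1)$ accuracy for the Ising perceptron.
- **Expectation propagation.** EP [9, 10] is very accurate in experiments [11], and formal corrections to it are known [12]. The error bounds of Dehaene and Barthelmé [13] concern fixed dimension. To my knowledge, uniqueness of the fixed point for log-concave likelihoods had not been proved.

### New results

Given site parameters $(\nu_i,\tau_i)$, define $q=N(m,\Sigma)$ by
$$\Sigma^{-1}=\Lambda+\sum_i\tau_ix_ix_i^\top,\qquad \Sigma^{-1}m=b+\sum_i\nu_ix_i.\tag{1}$$
Let $q_i=N(\mu_i,\sigma_i^2)$ be the law of $x_i^\top\beta$ under $q$. Put $h_i=\tau_i\sigma_i^2$ and
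$$p_i(u)\propto q_i(u)\,e^{-V_i(u)-\nu_iu+\tau_iu^2/2}.$$
An *EP fixed point* is a choice of sites such that $\Sigma\succ0$, every $h_i<1$, and every $p_i$ has mean $\mu_i$ and variance $\sigma_i^2$. The EP evidence is
$$Z_{\rm EP}=\det(2\pi\Sigma)^{1/2}e^{m^\top\Sigma^{-1}m/2}\prod_i\mathbb E_{q_i}e^{-V_i(u)-\nu_iu+\tau_iu^2/2}.$$
It involves only one-dimensional integrals.

**Theorem 1.** *For any design and any convex functions $V_i:\mathbb R\to\mathbb R$, there is exactly one EP fixed point. It is the global minimizer, and the only critical point, of the energy (3) below.*

For the accuracy results, fix $K\ge1$ and consider two conditions.

**(L)** Each $V_i$ is convex and $C^4$, with $|V_i^{(j)}|\le K$ for $j=2,3,4$.

**(D)** The rows $x_i$ are independent and symmetric, with covariance $I/n$. Each $\sqrt n\,x_i$ satisfies a logarithmic Sobolev inequality with constant $K$.

Logistic and probit regression satisfy (L). The ratio $Z/Z_{\rm EP}$ is invariant under linear changes of coordinates, so (D) covers centered Gaussian designs with any nonsingular covariance. In this scaling, a prior $N(0,s^2I)$ for unit-variance covariates has $\Lambda=I/(ns^2)$.

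**Theorem 2.** *Assume (D). Fix $0\prec\Lambda\preceq KI$, a number $k$ with $d+\log n\le k\le Kn$, and a continuous function $\underline\tau:\mathbb R\to(0,\infty)$. There are $c,C>0$, depending only on $K$ and $\underline\tau$, such that with probability at least $1-e^{-k}$,*
$$|\log Z-\log Z_{\rm EP}|\le Ck/n$$
*simultaneously for all $b$ and all $V_1,\dots,V_n$ satisfying (L), in each of two cases:*

*(a) $\Lambda\succeq I/K$;*

*(b) $k\le cn$, every $V_i''\ge\underline\tau$, and the minimizer $\hat\beta$ of $U$ satisfies $|\hat\beta|\le K\sqrt n$.*

The responses may depend on the design in any way. In the variable selection problem of [1], we obtain the following.

**Corollary 3.** *Consider logistic or probit regression with i.i.d. $N(0,\Gamma)$ covariates in $\mathbb R^p$, where $\Gamma\succ0$. Suppose the true coefficient satisfies $\beta_0^\top\Gamma\beta_0\le K$. Give each model $J\subset[p]$ a prior $N(0,\Lambda_J^{-1})$ with $\Lambda_J\preceq Kn\Gamma_{JJ}$. Let $1\le q\le p$ and $k=q\log(ep/q)+\log n$. If $k\le cn$, then with probability at least $1-2e^{-k}$,*
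$$\max_{|J|\le q}|\log Z(J)-\log Z_{\rm EP}(J)|\le Ck/n.$$
*Hence, for every prior on these models, EP gives every posterior model probability within a factor $e^{\pm2Ck/n}$.*

The error vanishes when $q\log(ep/q)=o(n)$, which is the usual threshold for consistent sparse estimation. No sparsity or minimum signal strength is required of $\beta_0$.

When $d\asymp n$, Theorem 2 determines $Z$ up to a bounded factor. Our last result determines it asymptotically. For $v>0$, let $\varphi_v$ be the $N(0,v)$ density and define the modified loss
$$\tilde V_i(f)=\sup_a\Big\{af-\log\int e^{au-V_i(u)}\varphi_v(u)\,du\Big\}-\frac{f^2}{2v}.$$
At the maximizing $a$, the law proportional to $e^{au-V_i(u)}\varphi_v(u)$ has mean $f$. Call its cumulants $\kappa_{ji}(f)$. Legendre duality, with the Poincaré and Cramér–Rao inequalities, gives $\tilde V_i''=1/\kappa_{2i}-1/v\in[0,K]$.

Let $\tilde U$ be $U$ with each $V_i$ replaced by $\tilde V_i$. In Theorem 4 and Section 6, $m$ denotes the minimizer of $\tilde U$, and
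$$H=\nabla^2\tilde U(m),\qquad \tau_i=\tilde V_i''(x_i^\top m),\qquad \kappa_{ji}=\kappa_{ji}(x_i^\top m),\qquad w_i=\kappa_{3i}/\kappa_{2i},$$
$$\Xi=\frac{\operatorname{tr}H^{-2}}{2n^2v^4}\Big\{\sum_i\Big(\kappa_{4i}-\frac{\kappa_{3i}^2}{\kappa_{2i}}\Big)+w^\top XH^{-1}X^\top w\Big\}.$$
The equation $v=n^{-1}\operatorname{tr}H^{-1}$ has a solution, because its right side is continuous in $v$ and bounded away from $0$ and $\infty$.

**Theorem 4.** *Let $1/K\le d/n\le K$, $I/K\preceq\Lambda\preceq KI$ and $b=0$. Let $(x_i,y_i)$ be i.i.d., with $x_i\sim N(0,I/n)$ and $y_i\in\{\pm1\}$. Suppose the law of $y_i$ given $x_i$ depends only on $x_i^\top\beta_0$, for a unit vector $\beta_0$. Let $V_i$ be the logistic or probit loss, and let $v$ be any measurable solution of $v=n^{-1}\operatorname{tr}H^{-1}$. Then, as $n\to\infty$, $1-\Xi$ is bounded away from zero with probability tending to one, and*
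$$Z=(1+o_P(1))\;e^{-\tilde U(m)}\,\frac{(2\pi)^{d/2}}{\sqrt{\det H}}\;\frac{\prod_i\sqrt{1+v\tau_i}}{\sqrt{1-\Xi}}.\tag{2}$$

The model may be misspecified, and $d$ may exceed $n$.

**Scope.** Unlike [1], the accuracy theorems use random designs and Gaussian priors. Section 3 gives an error criterion for fixed designs. Condition (L) excludes Poisson regression, although Theorem 1 includes it. Theorem 1 does not assert that the undamped EP iteration converges.

**Methods.** The energy (3) is a form of the free energy in [10]. Lemma 5 uses the $L^2$ method of [14]. Section 3 follows EP along Eldan's stochastic localization [15], as [16] does for the Thouless–Anderson–Palmer (TAP) approximation. Section 6 conditions on a TAP-type solution, in the spirit of [8, 17, 18].

**Conventions.** Constants $c,C$ may change from line to line. The norm $\|\cdot\|$ is the operator norm, and $\tau$ also denotes $\operatorname{diag}(\tau_i)$. We use two standard facts throughout. A density $e^{-W}$ with $\nabla^2W\succeq\alpha I$ satisfies the Poincaré inequality $\operatorname{Var}f\le\mathbb E|\nabla f|^2/\alpha$. A real log-concave variable with mean 0 and variance 1 has density at most 1, and each of its moments is universally bounded.

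## 2. Uniqueness of the fixed point

For a vector or scalar $\xi$, write $\mathbf t(\xi)=(\xi,(\xi\xi^\top-I)/\sqrt2)$.

**Lemma 5.** *Let $z$ have mean 0, variance 1 and density $e^{-W}$, where $W(z)-\alpha z^2/2$ is finite and convex and $\alpha>0$. Then $\operatorname{Cov}\mathbf t(z)\preceq I/\alpha$.*

*Proof.* We show that every polynomial $f$ satisfies
$$\operatorname{Var}f\le\frac{(\mathbb Ef')^2}{\alpha}+\frac{\operatorname{Var}f'}{2\alpha}.$$
For $f=a_1z+a_2(z^2-1)/\sqrt2$, the right side is $(a_1^2+a_2^2)/\alpha$, as required.

By mollification, we may assume that $W$ is smooth. For $\phi\in C_c^\infty$, put $\phi^*=W'\phi-\phi'$. Integration by parts gives $\mathbb Ef\phi^*=\mathbb Ef'\phi$. With the Poincaré inequality, it also gives
$$\mathbb E(\phi^*)^2=\mathbb E(\phi')^2+\mathbb EW''\phi^2\ge\alpha(\mathbb E\phi)^2+2\alpha\operatorname{Var}\phi.$$
The functions $\phi^*$ are dense among mean-zero functions in $L^2$, since a function orthogonal to all of them has zero distributional derivative. Thus $\operatorname{Var}f=\sup_\phi\{2\mathbb Ef'\phi-\mathbb E(\phi^*)^2\}$. Write $\mathbb Ef'\phi=\mathbb Ef'\,\mathbb E\phi+\operatorname{Cov}(f',\phi)$ and maximize the two parts separately. ∎

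*Proof of Theorem 1.* Define
$$\Phi_i(\mu,\sigma^2)=\sup_{a\in\mathbb R,\ \alpha\ge0}\Big\{a\mu-\frac\alpha2(\mu^2+\sigma^2)-\log\int e^{au-\alpha u^2/2-V_i(u)}du\Big\}+\frac12\log(2\pi e\sigma^2),$$
$$\mathcal E(m,\Sigma)=\tfrac12m^\top\Lambda m+\tfrac12\operatorname{tr}\Lambda\Sigma-b^\top m-\tfrac12\log\det(2\pi e\Sigma)+\sum_i\Phi_i(x_i^\top m,x_i^\top\Sigma x_i).\tag{3}$$

*Regularity.* The supremum is finite, by Jensen's inequality applied with the uniform law of mean $\mu$ and variance $\sigma^2$. As a function of the first two moments, it is the conjugate of a lower semicontinuous, strictly convex function. So it has a unique maximizer $(a_i,\alpha_i)$ and is $C^1$. It is smooth where $\alpha_i>0$.

The function $\Phi_i$ increases with $V_i$, and equals $V_i(\mu)$ when $V_i$ is affine. Comparison with a supporting line gives
$$\Phi_i(\mu,\sigma^2)\ge V_i(\mu).\tag{4}$$
Hence $\mathcal E$ has compact sublevel sets in $\mathbb R^d\times\{\Sigma\succ0\}$.

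*Critical points.* Put $\tau_i=\sigma_i^{-2}-\alpha_i$ and $\nu_i=\mu_i\sigma_i^{-2}-a_i$. Then
$$d\Phi_i=-\nu_i\,d\mu_i+\tfrac12\tau_i\,d(\mu_i^2+\sigma_i^2),$$
so the critical point equations are (1).

We always have $\tau_i\ge0$. This is clear if $\alpha_i=0$. If $\alpha_i>0$, the maximizing law has mean $\mu_i$ and variance $\sigma_i^2$, and Poincaré gives $\sigma_i^2\le1/\alpha_i$. At a critical point, therefore, $\Sigma^{-1}\succ\tau_ix_ix_i^\top$. This gives $h_i<1$, that is, $\alpha_i>0$.

Thus critical points correspond exactly to EP fixed points. Substitution gives $\mathcal E=-\log Z_{\rm EP}$ at such a point.

*The Hessian.* Fix a critical point $q$. As coordinates for nearby Gaussians, use their expectations of $\mathbf t(\Sigma^{-1/2}(\beta-m))$. These lie in $\mathbb R^d\oplus\mathrm{Sym}_d$, with the Frobenius inner product on the second summand. The statistic has identity covariance under $q$. Put
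$$e_i=\Sigma^{1/2}x_i/\sigma_i,\qquad L_i(a_1,a_2)=(a_1e_i,a_2e_ie_i^\top),\qquad M_i=\operatorname{Cov}_{p_i}\mathbf t\Big(\frac{u-\mu_i}{\sigma_i}\Big).$$
The conjugate of a log-Laplace transform has the inverse covariance as its Hessian. So the Hessian of $\mathcal E$ is
$$\mathcal A=I-\sum_iL_iD_iL_i^\top,\qquad D_i=I-M_i^{-1}.$$

Lemma 5 with $\alpha=1-h_i$ gives $D_i\preceq h_iI$. For symmetric $B$ we have $(e_i^\top Be_i)^2\le e_i^\top B^2e_i$, and therefore
$$\Big\|\sum_ia_iL_iL_i^\top\Big\|\le\Big\|\sum_ia_ie_ie_i^\top\Big\|\qquad(a_i\ge0).\tag{5}$$
By (1), $\sum_ih_ie_ie_i^\top=I-\Sigma^{1/2}\Lambda\Sigma^{1/2}$. It follows that $\sum_ih_i\le d$ and
$$\mathcal A\succeq\lambda_{\min}(\Sigma^{1/2}\Lambda\Sigma^{1/2})\,I\succ0.\tag{6}$$

Every critical point is thus a strict local minimum. A coercive $C^1$ function on Euclidean space with two strict local minima has a critical point that is not a local minimum [19, Theorem II.1.1]. Our domain is diffeomorphic to Euclidean space, so there is exactly one critical point. ∎

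## 3. The error of EP for a fixed design

Assume (L) from now on. Integration by parts under $p_i$ gives
$$\mathbb E_{p_i}V_i'=\tau_i\mu_i-\nu_i,\qquad h_i=\mathbb E_{p_i}\big[(u-\mu_i)(V_i'(u)-V_i'(\mu_i))\big].\tag{7}$$
In particular $0\le\tau_i\le K$.

Replace $\Lambda$ by $\Lambda_t=\Lambda+tI$, and regard all quantities as functions of $(t,b)$. They are smooth by (6) and the implicit function theorem. Differentiating $\log Z_{\rm EP}=-\min\mathcal E$ gives
$$\partial_t\log Z_{\rm EP}=-\tfrac12(|m|^2+\operatorname{tr}\Sigma),\qquad\nabla_b\log Z_{\rm EP}=m.$$
The Hessian $\chi=\nabla_b^2\log Z_{\rm EP}$ satisfies $y^\top\chi y=\langle\xi,\mathcal A^{-1}\xi\rangle$, where $\xi=(\Sigma^{1/2}y,0)$. With $r=\frac12\operatorname{tr}(\chi-\Sigma)$, we obtain
$$(\partial_t+\tfrac12\Delta_b)Z=0,\qquad(\partial_t+\tfrac12\Delta_b)Z_{\rm EP}=rZ_{\rm EP}.$$

Let $\beta^*$ be a draw from the posterior at $t=0$, let $B_t$ be an independent Brownian motion, and put $b_t=b+t\beta^*+B_t$. In its own filtration, $b_t$ is a diffusion with drift $\nabla_b\log Z(t,b_t)$. Set $\mathcal R=Z_{\rm EP}/Z$. By Itô's formula,
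$$\mathcal R(t,b_t)\exp\Big\{-\int_0^tr(s,b_s)\,ds\Big\}\quad\text{is a local martingale.}\tag{8}$$

Both $Z$ and $Z_{\rm EP}$ decrease when the $V_i$ increase, and they agree for quadratic $V_i$. At the posterior mode, sandwich each $V_i$ between its tangent line and its tangent parabola of curvature $K$. This gives the first bound below. The same lower bound on $Z$, combined with (4), gives the second:
$$|\log\mathcal R|\le\tfrac12\log\det(I+K\Lambda_t^{-1}X^\top X),\qquad\log\mathcal R\le\tfrac12\log\det\big(e\,\Sigma(\Lambda_t+KX^\top X)\big).\tag{9}$$
So $\mathcal R$ is bounded and tends to 1 uniformly in $b$ as $t\to\infty$. By (8),
$$|\log Z-\log Z_{\rm EP}|\le\int_0^\infty\sup_b|r(t,b)|\,dt.\tag{10}$$

The next lemma shows that $r$ involves only interactions between *distinct* observations.

**Lemma 6.** *Let $S=X\Sigma X^\top$ and $S'=X\Sigma^2X^\top$. There are numbers $|s_i|\le C$ such that*
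$$\Big|4r-\sum_{i\ne j}s_is_jS_{ij}^2S'_{ij}\Big|\le C\|S'\|\,(1+\|S\|)^2\,(1+\|\mathcal A^{-1}\|)\sum_{i\ne j}S_{ij}^4.$$
*Moreover, $\|\mathcal A-I\|\le C\|S\|\max_i\sigma_i$.*

*Proof.* Let $z=(u-\mu_i)/\sigma_i$ under $p_i$, with density $e^{-W}$. We first show that
$$|\mathbb Ez^3|\le C\sigma_i^3,\qquad\|D_i\|\le C\sigma_i^3,\qquad|(D_i)_{22}|\le C\sigma_i^4.\tag{11}$$
Because $z$ has density at most 1,
$$\det M_i=\tfrac12\mathbb E(z^2-z\,\mathbb Ez^3-1)^2\ge c.$$
So $M_i$ and $M_i^{-1}$ are bounded, which settles the case $\sigma_i\ge1$.

For $\sigma_i\le1$, write $W'(z)=w_0+w_1z+w_2z^2+O(\sigma_i^4|z|^3)$, where $w_2=O(\sigma_i^3)$. Apply the identities $\mathbb E[z^jW']=j\,\mathbb Ez^{j-1}$ as follows.

- The cases $j=0,1$ give $w_0=O(\sigma_i^3)$ and $w_1=1+O(\sigma_i^3)$.
- The cases $j=2,4$ give $\mathbb Ez^3,\mathbb Ez^5=O(\sigma_i^3)$.
- The cases $j=1,3$ then give $w_1=1+O(\sigma_i^4)$ and $\mathbb Ez^4=3+O(\sigma_i^4)$.

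The entries of $M_i$ are $1$, $\mathbb Ez^3/\sqrt2$ and $(\mathbb Ez^4-1)/2$, so (11) follows. Set $s_i=\mathbb Ez^3/\sigma_i^3$.

Fix $y\in\mathbb R^d$ and put
$$\xi=(\Sigma^{1/2}y,0),\quad\alpha_i=\frac{x_i^\top\Sigma y}{\sigma_i},\quad a_i=\frac{s_i\sigma_i^3\alpha_i}{\sqrt2},\quad n_i=\sum_{j\ne i}(e_i^\top e_j)^2a_j.$$
Let $\zeta=\xi+\sum_iL_i(0,a_i)$. Then $L_i^\top\zeta=(\alpha_i,a_i+n_i)$. Since $(\alpha_i,a_i)=M_i(\alpha_i,0)$, we have $D_i(\alpha_i,a_i)=(0,a_i)$. Hence $\mathcal A\zeta=\xi-\omega$, where $\omega=\sum_iL_iD_i(0,n_i)$. Expanding $\langle\xi,\mathcal A^{-1}\xi\rangle$ gives
$$y^\top(\chi-\Sigma)y=\sum_ia_in_i+\sum_i(D_i)_{22}n_i^2+\langle\omega,\mathcal A^{-1}\omega\rangle.$$
The matrix $(S_{ij}^2)$ has norm at most $\|S\|^2$. So (11) gives $|\omega|^2\le C(\|S\|+\|S\|^2)\sum_i\sigma_i^4n_i^2$. Also,
$$\sigma_i^2n_i=2^{-1/2}\sum_{j\ne i}S_{ij}^2s_j\,x_j^\top\Sigma y.$$
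Summing over an orthonormal basis of vectors $y$, we get
$$\sum_y\sum_ia_in_i=\tfrac12\sum_{i\ne j}s_is_jS_{ij}^2S'_{ij},\qquad\sum_y\sum_i\sigma_i^4n_i^2\le C\|S'\|\sum_{i\ne j}S_{ij}^4.$$
This proves the first claim. The second follows from (5), (11) and $\|\sum_i\sigma_i^2e_ie_i^\top\|=\|S\|$. ∎

## 4. Random designs

The weights $s_i$ and $\tau_i$ depend on $X$, so we bound the sums in Lemma 6 uniformly over all weights. For $\Theta\subset[-K,K]^N$, let $\Theta_\varrho$ be its open $\varrho$-neighborhood in $\mathbb C^N$ in the supremum norm, where $\varrho\le1$.

**Lemma 7.** *Suppose that, on an event $\Omega$, the random vector-valued function $f$ is bounded and holomorphic on $\Theta_\varrho$. Suppose also that*
$$\mathbb P(\Omega,\ |f(z)|>Au)\le e^{-uN}\qquad(z\in\Theta_\varrho,\ u\ge1).$$
*Then $\mathbb P(\Omega,\ \sup_{\Theta_{\varrho/2}}|f|>CAu)\le e^{-uN}$ for $u\ge1$, with $C=C(K,\varrho)$.*

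*Proof.* For $j\ge1$, let $\varrho_j=\varrho(1-2^{-j})$ and $F_j=\sup_{\Theta_{\varrho_j}}|f|$. Choose a net in $\Theta_{\varrho_j}$ with mesh $(\varrho_{j+1}-\varrho_j)/4$ and at most $e^{CjN}$ points. Outside a subset of $\Omega$ of probability at most $e^{-uN}$, we have $|f|\le CAju$ on the $j$th net for every $j$.

Let $z'$ be the net point nearest to $z\in\Theta_{\varrho_j}$. The function $\lambda\mapsto f(z'+\lambda(z-z'))$ is holomorphic and bounded by $F_{j+1}$ on $|\lambda|<4$. The Schwarz lemma gives $|f(z)-f(z')|\le F_{j+1}/2$. Thus $F_j\le CAju+F_{j+1}/2$. Iterate, using that the $F_j$ are bounded. ∎

Take the setting of Theorem 2 and put $\epsilon=k/n$. By (D), tensorization and Herbst's argument, every $f$ that is $L$-Lipschitz in the Frobenius norm satisfies
$$\mathbb P(|f(X)-\mathbb Ef(X)|>u)\le2e^{-cnu^2/L^2}.\tag{12}$$

Let $\Omega_0$ be the event that $\|X\|\le C$ and $\max_i|x_i|^2\le C\epsilon$. In case (b), require in addition that
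$$\sum_{i\in\mathcal I}x_ix_i^\top\succeq cI\quad\text{whenever }|\mathcal I|\ge(1-\eta)n,\tag{13}$$
for a small constant $\eta$. Then $\mathbb P(\Omega_0^c)\le e^{-k}/3$.

Indeed, the first two bounds follow from (12) and a net argument. For (13), fix a unit vector $y$. By the Paley–Zygmund and Chernoff inequalities, with probability at least $1-e^{-cn}$ there are $2\eta n$ indices with $\sqrt n|x_i^\top y|\ge1/2$. A net of size $C^d$ completes the argument.

In case (a), let $\mathcal T=[0,K]^n$. In case (b), let $\mathcal T$ consist of those $\tau\in[0,K]^n$ with at least $(1-\eta)n$ coordinates $\ge\tau_0$. The constant $\tau_0>0$ is chosen in Section 5. For $z=(s,\tau,\theta)\in\Theta=[-1,1]^n\times\mathcal T\times[0,1]$, define
$$H_z=\theta(\Lambda+X^\top\tau X)+(1-\theta)I,\qquad P=XH_z^{-1}X^\top,\qquad P'=XH_z^{-2}X^\top,$$
$$Q=\Big(\sum_{i\ne j}|P_{ij}|^4+|P'_{ij}|^4\Big)^{1/2},\qquad T=\sum_{i\ne j}s_is_jP_{ij}^2P'_{ij}.$$

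**Proposition 8.** *With probability at least $1-e^{-k}$, the event $\Omega_0$ holds and $\sup_\Theta(Q+|T|)\le C\epsilon$.*

*Proof.* On $\Omega_0$ we have $H_z\succeq cI$ for $z\in\Theta$. So $\|H_z^{-1}\|\le C$ on $\Theta_\varrho$ for a small constant $\varrho$. Fix $z\in\Theta_\varrho$. The resolvent identity shows that, as functions of $X\in\Omega_0$:

- the matrices $P$ and $P'$ are $C$-Lipschitz in the Frobenius norm;
- each of their entries is $C\sqrt\epsilon$-Lipschitz and bounded by $C\epsilon$.

Changing the signs of rows preserves the law of $X$, the event $\Omega_0$ and the matrix $H_z$. Suppose $f$ is $L$-Lipschitz on a sign-invariant set $\Omega$ and averages to zero over sign changes. Extend its real and imaginary parts to Lipschitz functions on the whole space, and subtract their sign averages. The results have mean zero, so (12) gives
$$\mathbb P(\Omega,\ |f|>u)\le4e^{-cnu^2/L^2}.\tag{14}$$

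Apply (14) to the off-diagonal entries of $P$ and $P'$. This gives $\mathbb E[Q^2;\Omega_0]\le Cn^2(\epsilon/n)^2$. Hence $Q\le C\epsilon$ on a subset of $\Omega_0$ of probability at least $1/4$.

Now $Q$ is the Euclidean norm of the holomorphic vector $(P_{ij}^2,(P'_{ij})^2)_{i\ne j}$, and it is $C\epsilon$-Lipschitz on $\Omega_0$. Applying (12) to an extension verifies the hypothesis of Lemma 7, with $A=C\epsilon$ and $N=2n+1$. Therefore the sign-invariant event
$$\Omega_1=\Omega_0\cap\Big\{\sup_{\Theta_{\varrho/2}}Q\le C\epsilon\Big\}$$
satisfies $\mathbb P(\Omega_0\setminus\Omega_1)\le e^{-k}/3$.

For two designs $X$ and $\tilde X$, Cauchy–Schwarz gives
$$|T-\tilde T|\le C(Q+\tilde Q)\big(\|P-\tilde P\|_F+\|P'-\tilde P'\|_F\big).\tag{15}$$
So $T$ is $C\epsilon$-Lipschitz on $\Omega_1$ for $z\in\Theta_{\varrho/2}$. Its sign average is zero. Apply (14) and Lemma 7 once more. ∎

## 5. Proofs of Theorem 2 and Corollary 3

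Work on the event of Proposition 8. With $\theta=1/(1+t)$, we have $S=\theta P$ and $S'=\theta^2P'$. By Lemma 6,
$$|r(t,b)|\le C\epsilon(1+t)^{-4}\quad\text{whenever }\tau\in\mathcal T\text{ and }\|\mathcal A^{-1}\|\le C.\tag{16}$$

**Case (a).** Both conditions in (16) always hold, by (6) and (7). So (10) proves the claim.

**Remark 9.** In case (a), move $X$ by a bounded amount in Frobenius norm. Then $P$ and $P'$ move by a bounded amount in that norm, uniformly on $\Theta$. So $Q$ stays bounded, and so does $T$, by (15). Thus $|\log Z-\log Z_{\rm EP}|\le C$ for the new design. This holds for all $b$, all sites satisfying (L), and all precisions $\Lambda+tI$ with $t\ge0$.

**Case (b).** Let $\mathcal B$ be the closed ball of radius $\sqrt n$ around the mode $\hat\beta$ of the original posterior. For $\beta\in\mathcal B$, all but $\eta n$ indices satisfy $|x_i^\top\beta|\le C$. By (13), $\nabla^2U\succeq\lambda I$ on $\mathcal B$ for a constant $\lambda>0$.

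Suppose the EP mean at $(t,b_t)$ lies in $\mathcal B$. For indices with $|\mu_i|\le C$, (7) and the density bound give
$$1>h_i\ge c\,\mathbb E_{p_i}\min\{|u-\mu_i|^2,|u-\mu_i|\}\ge c\min\{\sigma_i^2,\sigma_i\}.$$
For these indices $\sigma_i\le C$, and so $\tau_i=h_i/\sigma_i^2\ge\tau_0$ for a constant $\tau_0>0$. Hence $\tau\in\mathcal T$, $\Sigma\preceq CI/(1+t)$ and $\max_i\sigma_i^2\le C\epsilon$. For small $\epsilon$, Lemma 6 gives $\|\mathcal A^{-1}\|\le2$. So (16) applies, and (9) gives $\mathcal R\le e^{Cd}$.

It remains to show that the EP mean rarely leaves $\mathcal B$. By (7),
$$(\mathbb E_{p_i}V_i'-V_i'(\mu_i))^2\le Kh_i.$$
Combining this with (1), (7) and $\sum_ih_i\le d$, we get
$$|\nabla U(m)+t(m-\beta^*)-B_t|\le C\sqrt d.$$
If $|m-\hat\beta|\ge\sqrt n$, take the component along $m-\hat\beta$ and use convexity. This gives
$$(\lambda+t)\sqrt n\le t|\beta^*-\hat\beta|+|B_t|+C\sqrt d.$$
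For small $d/n$, this is impossible at $t=0$. It is impossible at every $t$ if
$$|\beta^*-\hat\beta|\le\sqrt n/2\quad\text{and}\quad|B_t|\le(\lambda+t)\sqrt n/2\ \text{ for all }t.$$

The second condition fails with probability at most $5^de^{-\lambda n/8}$, by a net and the Brownian line-crossing formula. For the first, the inequality $U((\beta+\hat\beta)/2)\le(U(\beta)+U(\hat\beta))/2$ implies
$$\mathbb Ee^{(U(\beta^*)-U(\hat\beta))/2}\le2^d.$$
So the first condition fails with probability at most $2^de^{-\lambda n/16}$.

The EP mean therefore reaches $\partial\mathcal B$ with probability at most $e^{-c'n}$. Stop the martingale (8) when it does. This gives
$$e^{-C\epsilon}(1-e^{-c'n})\le\mathcal R(0,b)\le e^{C\epsilon}(1+e^{Cd-c'n}),$$
which proves case (b). ∎

*Proof of Corollary 3.* Whiten and rescale each model, so that (D) holds and $\Lambda\preceq KI$. Write $V_i(u)=\ell(y_iu)$. Both losses satisfy $\ell(u)\ge u_-/2$ and $\ell(0)=\log2$, where $u_-=\max(-u,0)$. Since $U(\hat\beta)\le U(0)$,
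$$\sum_i(y_ix_i^\top\hat\beta)_-\le2n.$$

The true linear predictor has variance at most $K$. Hence $\mathbb P(y_i\sqrt n\,x_i^\top\theta\le-1/2)\ge c$ for every unit vector $\theta$. Chernoff's inequality, the bound $\|X\|\le C$ and a net of size $C^q$ give
$$\inf_{|\theta|=1}\sum_i(y_ix_i^\top\theta)_-\ge c\sqrt n$$
with probability at least $1-e^{-c'n}$. On this event $|\hat\beta|\le C\sqrt n$.

There are at most $e^k$ models. Apply Theorem 2(b) with $2k$ in place of $k$, and take a union bound. ∎

## 6. Proof of Theorem 4

We compare $Z$ with a Gaussian integral, conditionally on the minimizer $m$. Theorem 2 bounds their ratio. We deduce that the ratio concentrates, and identify its value by a first-moment calculation.

### 6.1 Centering

On the event $\|X\|\le C$, every solution $v$ lies in a fixed compact subinterval of $(0,\infty)$. Fix a deterministic $v$ in that interval. Allow a linear term $b$, with $|b|\le1$, in $U$ and $\tilde U$. Put $f=Xm$, $g_i=-\tilde V_i'(f_i)$ and
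$$W_i(u)=V_i(f_i+u)+g_iu-\tilde V_i(f_i),\qquad W_i^\circ(u)=\tfrac12\tau_iu^2-\tfrac12\log(1+v\tau_i).$$
Then $e^{-W_i}\varphi_v$ is a probability density with mean 0 and higher cumulants $\kappa_{ji}$. The density $e^{-W_i^\circ}\varphi_v$ is that of $N(0,\kappa_{2i})$.

For a design $X$, let
$$Z_W(X)=\int\exp\Big\{-\tfrac12\delta^\top\Lambda\delta-\sum_iW_i(x_i^\top\delta)\Big\}d\delta.$$
Define $Z_\circ(X)$ in the same way from the $W_i^\circ$, and put $\mathcal D=\log(Z_W/Z_\circ)$. Since $\Lambda m-b=X^\top g$,
$$Z=e^{-\tilde U(m)}Z_W,\qquad Z_\circ=\frac{(2\pi)^{d/2}}{\sqrt{\det H}}\prod_i\sqrt{1+v\tau_i},\qquad H=\Lambda+X^\top\tau X.$$
We must show that, with probability tending to one, $\mathcal D$ is bounded and $e^{-2\mathcal D}=1-\Xi+o(1)$.

The derivatives $\partial_v\tilde V_i$, $\partial_v\tilde V_i'$, $\partial_v\kappa_{ji}$ and $\partial_f\kappa_{ji}$ are expressed through centered moments of the tilted laws, and so are bounded. On $\|X\|\le C$, it follows that $\log Z$, $\tilde U(m)$, $\log Z_\circ$, $\operatorname{tr}H^{-1}$ and $\Xi$ are $Cn$-Lipschitz in $(v,b)$.

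We may therefore take an independent $b\sim N(0,n^{-6}I)$ and restrict $v$ to a grid of mesh $n^{-2}$. It suffices to treat simultaneously all grid points with $|\operatorname{tr}H^{-1}-nv|\le1$.

### 6.2 The conditional law of the design

Let $\Pi$ be the projection onto $\operatorname{span}(\beta_0,m)$, and put
$$\Pi^\perp=I-\Pi,\qquad\hat g=g/|g|,\qquad\bar X=X\Pi+\hat g\hat g^\top X\Pi^\perp.$$
Write $\bar x_i$ for the rows of $\bar X$. We claim that, for each $v$, with probability $1-o(n^{-2})$,
$$|b|\le1,\qquad\|\bar X\|\le C,\qquad\max_i(|\bar x_i|+|\hat g_i|)\le Cn^{-1/2}\log n.\tag{17}$$

Let $m^{(i)}$ minimize $\tilde U$ with observation $i$ removed. On $\|X\|\le C$, strong convexity gives $|m|,|m^{(i)}|\le C\sqrt n$ and
$$|m-m^{(i)}|\le C(1+|x_i^\top m^{(i)}|).$$
Since $m^{(i)}$ is independent of $x_i$, we get $\max_i(|f_i|+|g_i|)\le C\log n$ with the required probability. Likewise $\max_i|x_i^\top\beta_0|\le n^{-1/2}\log n$.

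The derivative $\tilde V_i'$ is a tilted average of $V_i'$, so it never vanishes. Half of the $f_i$ are bounded by a constant, and hence $|g|\ge c\sqrt n$.

It remains to show that $m$ has distance at least $\eta\sqrt n$ from $\mathbb R\beta_0$, for a small constant $\eta$. Otherwise, $|\nabla\tilde U(\alpha\beta_0)|\le C\eta\sqrt n$ for one of $O(1/\eta)$ fixed values $|\alpha|\le C\sqrt n$. Condition on $(y,X\beta_0,b)$ with $|X\beta_0|\le C$. The component of this gradient orthogonal to $\beta_0$ is then Gaussian, with covariance at least $cI$ by the argument just used for $|g|$. For small $\eta$, the event has probability at most $e^{-cn}$. These bounds prove (17).

Now condition on $(y,X\beta_0)$. For fixed $X$, the map $m\mapsto b=\Lambda m-X^\top g$ is a diffeomorphism with Jacobian $\det H$. Relative to the conditional law of $X$ times Lebesgue measure, the pair $(X,m)$ therefore has density
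$$\det H\cdot p_b(\Lambda m-X^\top g),$$
where $p_b$ is the density of $b$.

Condition further on $m$, $Xm$ and $X^\top g$. This fixes $W_i$, $\tau_i$, $\bar X$ and the factor $p_b$. The conditional law of $X$ then has density $\det H/\mathbb E_0\det H$ relative to the law $\mathbb P_0$ of
$$X=\bar X+(I-\hat g\hat g^\top)G\,\Pi^\perp,\qquad G_{ij}\text{ i.i.d. }N(0,1/n).$$

With $\tau$ fixed, we have $\|\tau^{1/2}XH^{-1/2}\|\le1$. So $\log\det H$ and $\operatorname{tr}H^{-1}$ are globally $C\sqrt n$-Lipschitz in $X$. Under $\mathbb P_0$ they have sub-Gaussian fluctuations of order one. In particular,
$$\mathbb E_0(\det H)^2\le C(\mathbb E_0\det H)^2,\qquad\mathbb E_0Z_\circ^2\le C(\mathbb E_0Z_\circ)^2.\tag{18}$$
By Cauchy–Schwarz and a union bound over the grid, Theorem 4 follows from the next statement.

**Proposition 10.** *Fix $\varepsilon>0$. For large $n$, uniformly over conditioned data satisfying (17), the following has $\mathbb P_0$-probability at least $1-e^{-c\sqrt n}$: either $|\operatorname{tr}H^{-1}-nv|>1$, or*
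$$|\mathcal D|\le C\quad\text{and}\quad|e^{-2\mathcal D}-(1-\Xi)|\le\varepsilon.$$

If $|\mathbb E_0\operatorname{tr}H^{-1}-nv|>n^{1/4}$, the first alternative holds with the required probability. So we assume from now on that
$$\operatorname{tr}H^{-1}-nv=O(n^{1/4})\quad\text{in every }L^p(\mathbb P_0),\ p<\infty.\tag{19}$$

### 6.3 The ratio is bounded

Write $S=XH^{-1}X^\top$. Fix $i$, and set $\bar x_i$ and $\hat g_i$ to zero in the formula for $X$. This is a perturbation of bounded rank, with norm at most $|\bar x_i|+C|\hat g_i|\|G\|$. It makes row $i$ equal to $\Pi^\perp G_i$, independent of the other rows.

By the Sherman–Morrison formula, the new value of $S_{ii}$ is $Y_i/(1+\tau_iY_i)$, where $Y_i$ is a quadratic form in $G_i$. Its conditional mean is $n^{-1}\operatorname{tr}H^{-1}+O(1/n)$, and its fluctuations are $O(n^{-1/2})$. Since $\kappa_{2i}=v/(1+v\tau_i)$, (19) gives
$$\|S_{ii}-\kappa_{2i}\|_{L^4}\le C(|\bar x_i|+|\hat g_i|+n^{-1/2}).$$

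Also $\|X-G\|_F\le C(1+\|G\|)$. Apply Proposition 8 to $G$, with precision $\Lambda-I/(2K)$ and a larger $K$. We obtain a set $\mathcal X$ with $\mathbb P_0(\mathcal X)\ge1/2$ on which Remark 9 applies and
$$\|X\|\le C,\quad|\operatorname{tr}H^{-1}-nv|\le\sqrt n,\quad\sum_i(S_{ii}-\kappa_{2i})^2\le C,\quad\max_i|S_{ii}-\kappa_{2i}|=o(1).$$

Take $X\in\mathcal X$. Perturb both $Z_W$ and $Z_\circ$ in any one of four ways:

1. multiply the integrand by $e^{b'^\top\delta}$;
2. replace $\Lambda$ by $\Lambda+tI$;
3. shift the argument of site $i$ by $a_i$;
4. replace $X$ by $X+Y$.

Here $|b'|,\sqrt n|t|,|a|,\|Y\|_F\le c_0$ for a small constant $c_0$. We claim that
$$|\log Z_W-\log Z_\circ|\le C\quad\text{for all these perturbations, including zero.}\tag{20}$$

Let $\mathcal E_W$ and $\mathcal E_\circ$ be the two EP energies. By Remark 9, it suffices to compare their minima. The minimizer $q_\circ$ of $\mathcal E_\circ$ is the Gaussian posterior, and its mean is bounded. Let $\eta_i$ be the distance from $(0,\kappa_{2i})$ to the mean and variance of the $i$th site argument under $q_\circ$. Then $\sum_i\eta_i^2\le C$ and $\max_i\eta_i\le Cc_0+o(1)$.

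At $(0,\kappa_{2i})$, the functions $\Phi_i$ for $W_i$ and $W_i^\circ$ have the same value and the same maximizer $(0,1/v)$. So they have the same gradient there. Their second derivatives are bounded in a fixed neighborhood, because the covariance of $(u,u^2)$ is bounded above and below for nearby tilted laws. Therefore
$$\mathcal E_W(q_\circ)=-\log Z_\circ+O(1).$$
For the same reason, the differential of $\mathcal E_W$ at $q_\circ$, in moment coordinates, is $q\mapsto\mathbb E_qF$, where
$$F(\delta)=\sum_i\big\{\nu_i'x_i^\top\delta+\tfrac12\tau_i'(x_i^\top\delta)^2\big\},\qquad|\nu_i'|+|\tau_i'|\le C\eta_i.$$

For $\lambda\in[0,1]$, put
$$j(\lambda)=\min_q\{\mathcal E_W(q)-\lambda(\mathbb E_qF-\mathbb E_{q_\circ}F)\}.$$
For small $c_0$, the function minimized is, up to a constant, an EP energy with prior precision between $cI$ and $CI$. At $\lambda=1$ it has $q_\circ$ as a critical point. By Theorem 1, $j(1)=\mathcal E_W(q_\circ)$ and $j'(1)=0$.

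Let $m_\lambda$ be the mean of the minimizer. The variance of $F$ under that minimizer is at most $C(1+|m_\lambda|^2)$. So (6) gives
$$|m_\lambda'|\le C(1+|m_\lambda|),\qquad|j''(\lambda)|\le C(1+|m_\lambda|^2).$$
Grönwall's inequality yields $|j(0)-j(1)|\le C$. This proves (20).

### 6.4 The ratio concentrates

Let $\mathbb E_W$ denote expectation under the normalized integrand of $Z_W$. Write $W'=(W_i'(x_i^\top\delta))_i$, and let $W''$ be the corresponding diagonal matrix. By Poincaré, the covariances of $\delta$ and $W'$ have bounded operator norm when $\|X\|$ is bounded.

By Jensen's inequality, the four perturbations change $\log Z_W$ by at least
$$b'^\top\mathbb E_W\delta,\quad-\tfrac t2\mathbb E_W|\delta|^2,\quad-a^\top\mathbb E_WW'-\tfrac K2|a|^2,\quad\langle\nabla_X\log Z_W,Y\rangle-\tfrac K2\mathbb E_W|Y\delta|^2.$$
Up to $O(1)$, they change $\log Z_\circ$ by $0$, $-\frac t2\operatorname{tr}H^{-1}$, $0$ and $\langle\nabla_X\log Z_\circ,Y\rangle$, respectively. Apply (20) to each in turn. On $\mathcal X$ this gives
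$$|\mathbb E_W\delta|+|\mathbb E_WW'|+n^{-1/2}\big|\mathbb E_W|\delta|^2-nv\big|+|\mathcal D|+\|\nabla_X\mathcal D\|_F\le C.\tag{21}$$

We extend (21), with a constant $C_R$, to the Frobenius $R$-neighborhood $\mathcal X_R$ of $\mathcal X$. Move $X$ in a direction $Y$ with $\|Y\|_F=1$, and put $A=1+|\mathbb E_W\delta|+|\mathbb E_WW'|$. The potential has derivative $J=W'^\top Y\delta$. Poincaré gives $\operatorname{Var}_WJ\le C_RA^2$. With dots denoting derivatives along the motion,
$$(\mathbb E_W\delta)^\cdot=-\operatorname{Cov}_W(\delta,J),\qquad(\mathbb E_WW')^\cdot=\mathbb E_W[W''Y\delta]-\operatorname{Cov}_W(W',J).$$
So $|\dot A|\le C_RA$, and $A$ stays bounded. It follows that
$$(\mathbb E_W|\delta|^2)^\cdot=-\operatorname{Cov}_W(|\delta|^2,J)=O_R(\sqrt n),$$
$$(\log Z_W)^{\cdot\cdot}=\operatorname{Var}_WJ-\mathbb E_W[(Y\delta)^\top W''Y\delta]=O_R(1).$$
The Hessian of $\log Z_\circ$ is bounded too. This proves (21) on $\mathcal X_R$.

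Gaussian isoperimetry gives $\mathbb P_0(\mathcal X_R^c)\le e^{-nR^2/2}$. Since $\mathcal D$ and its gradient are bounded on $\mathcal X_2$, the function $\mathcal D$ is $C$-Lipschitz on $\mathcal X_1$. So is $\Xi$. Hence there are bounded numbers $\mathcal D_0,\Xi_0$, depending on the conditioned data, such that
$$\mathbb P_0(|\mathcal D-\mathcal D_0|+|\Xi-\Xi_0|>u)\le Ce^{-cnu^2}\qquad(0<u\le1).\tag{22}$$

It remains to show that $e^{-2\mathcal D_0}-(1-\Xi_0)\to0$ along any sequence of conditioned data satisfying (17) and (19). We may pass to subsequences.

### 6.5 The value of the ratio

Let $\Pi'$ project onto the row space of $\bar X$, which has dimension at most 3. Put
$$\rho=\frac{|\Pi^\perp\delta|^2-nv}{\sqrt n},\qquad\mathcal W_M=\{\delta:|\rho|\le M,\ |\Pi'\delta|\le M\}.$$
Let $Z_W^M$ be the integral $Z_W$ restricted to $\mathcal W_M$.

On the support of $\mathbb P_0$ we have $Z_W=e^{\tilde U(m)}Z\le e^{Cn}$, because $V_i\ge0$ and $\tilde U(m)\le\tilde U(0)$. Also $\mathbb E_0Z_\circ\ge e^{-Cn}$. For a large fixed $R$, the contribution of $\mathcal X_R^c$ to $\mathbb E_0Z_W/\mathbb E_0Z_\circ$ is therefore $o(1)$. On $\mathcal X_R$, (21) and Poincaré give $\mathbb E_W(|\rho|+|\Pi'\delta|)\le C$. With (18) and (22), this yields
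$$\frac{\mathbb E_0Z_W^M}{\mathbb E_0Z_\circ}=e^{\mathcal D_0}+O(1/M)+o(1).\tag{23}$$

Fix $M$ and $\delta\in\mathcal W_M$. Put $a=\bar X\delta$ and $v'=v+\rho/\sqrt n$. By (17), $|a|\le CM$ and $\max_i|a_i|\to0$. The vector $X\delta-a$ has law $N(0,v'I)$ conditioned to be orthogonal to $\hat g$. Consequently
$$\mathbb E_0e^{-\sum_iW_i(x_i^\top\delta)}=\exp\Big\{\sum_i\psi_i(a_i,v')\Big\}\sqrt{2\pi v'}\;p_*(0).\tag{24}$$
Here $\psi_i(a,v')=\log\int e^{-W_i(a+u)}\varphi_{v'}(u)\,du$. The function $p_*$ is the density of $\sum_i\hat g_i\xi_i$, where the $\xi_i$ are independent with densities proportional to $e^{-W_i(a_i+u)}\varphi_{v'}(u)$.

At $(0,v)$, the function $\psi_i$ and its first two $a$-derivatives agree with those of its Gaussian counterpart $\psi_i^\circ$, and $\partial_a\psi_i=0$. Its third and fourth $a$-derivatives are $\kappa_{3i}/v^3$ and $\kappa_{4i}/v^4$. Derivatives of each fixed order are uniformly bounded nearby.

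Use the heat equation $\partial_{v'}\psi_i=\frac12(\partial_a^2\psi_i+(\partial_a\psi_i)^2)$ and Taylor's formula. Since $\sum_i(|a_i|+n^{-1/2})^3\to0$, we obtain, uniformly on $\mathcal W_M$,
$$\sum_i(\psi_i-\psi_i^\circ)(a_i,v')=\frac{\rho}{2v^3\sqrt n}\sum_i\kappa_{3i}a_i+\frac{\rho^2}{8v^4n}\sum_i\kappa_{4i}+o(1).\tag{25}$$
Similarly, $\mathbb E\xi_i=v'\partial_a\psi_i$ exceeds its Gaussian counterpart by
$$\frac{\rho\kappa_{3i}}{2v^2\sqrt n}+O(a_i^2+1/n),$$
and $\operatorname{Var}\xi_i=\kappa_{2i}+o(1)$.

Now apply (24) also to the Gaussian sites $W_i^\circ(u)-\rho\gamma_iu$, where $\gamma=w/(2v^2\sqrt n)$. This linear tilt produces the same shift of the means, to the same accuracy. It adds to $\sum_i\psi_i^\circ$ the first term on the right of (25), plus $\frac12\rho^2\sum_i\gamma_i^2\kappa_{2i}+o(1)$.

In both models, $\sum_i\hat g_i\xi_i$ is log-concave. It is asymptotically normal by Lyapunov's theorem, since $\max_i|\hat g_i|\to0$. The two means are bounded and differ by $o(1)$. The two variances are bounded above and below and differ by $o(1)$. Weak convergence of log-concave laws to a nondegenerate normal law implies uniform convergence of their densities [20, Proposition 2]. So the two values of $p_*(0)$ have ratio $1+o(1)$, uniformly on $\mathcal W_M$.

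Integrating over $\delta$, we find
$$\mathbb E_0Z_W^M=(1+o(1))\,\mathbb E_0[Z_\circ I_M(X)],\tag{26}$$
where
$$I_M(X)=\mathbb E_{\delta\sim N(0,H^{-1})}\big[\mathbf 1_{\mathcal W_M}e^{\rho\,\gamma^\top X\delta+\alpha\rho^2}\big],\qquad\alpha=\frac1{8v^4n}\sum_i\Big(\kappa_{4i}-\frac{\kappa_{3i}^2}{\kappa_{2i}}\Big).$$

Under $N(0,H^{-1})$, (19) and Lyapunov's theorem show that $\rho$ is asymptotically $N(0,2n^{-1}\operatorname{tr}H^{-2})$. It is asymptotically independent of the at most four linear forms $(\Pi'\delta,\gamma^\top X\delta)$, because resampling those Gaussian directions changes $\rho$ by $O_P(n^{-1/2})$.

The covariance matrix of these forms and the number $n^{-1}\operatorname{tr}H^{-2}$ are bounded and Lipschitz on $\|X\|\le C$, so they concentrate. Pass to a subsequence along which they converge in probability to constants, and along which $\alpha$, $\mathcal D_0$ and $\Xi_0$ converge.

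Then $I_M(X)$ converges in probability to a constant $I_M$. It is bounded by $e^{CM^2(1+\|X\|^2)}$, and hence is bounded in $L^4(\mathbb P_0)$ for large $n$. By (18), (23) and (26),
$$I_M=\lim e^{\mathcal D_0}+O(1/M).$$

Let $M\to\infty$ and integrate out the linear forms. By monotone convergence, $I_M$ increases to the Gaussian expectation of $\exp\{\rho^2(\alpha+\frac12\gamma^\top S\gamma)\}$, evaluated at the limiting parameters. By definition,
$$4n^{-1}\operatorname{tr}H^{-2}\,\big(\alpha+\tfrac12\gamma^\top S\gamma\big)=\Xi.$$
So this expectation is $(1-\lim\Xi_0)^{-1/2}$ if $\lim\Xi_0<1$, and is infinite otherwise. Since $\mathcal D_0$ is bounded, it must be finite. Therefore $\lim e^{-2\mathcal D_0}=1-\lim\Xi_0$.

Together with (22), this proves Proposition 10 and Theorem 4. ∎
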